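\documentclass[letterpaper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.05in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\ee}{\mathrm e}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\newcommand{\bq}{\mathbf q}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\be}{\mathbf e}
\newcommand{\ba}{\mathbf a}
\newcommand{\one}{\mathbf 1}
\newcommand{\sQ}{\mathsf Q}
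\newcommand{\sD}{\mathsf D}
\newcommand{\Af}{\mathfrak A}
\newcommand{\scp}[2]{\langle #1,#2\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\title{\bfseries Eigenvector universality at the Haar rate\\ for generalized Wigner matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the joint law of finitely many eigenvector projections of a real symmetric generalized Wigner matrix up to an error $N^{-1+\kappa}$ in Kolmogorov distance. At this precision the law is still Gaussian, but its covariance carries an explicit correction of order $N^{-1/2}$ produced by the third moments of the entries. The result holds at every index in the spectrum and needs no smoothness, so it covers random sign matrices. In particular, eigenvector entries become normal at the rate $N^{-1+\kappa}$, where the exponent $1$ is optimal already for Haar measure. For smooth entries the approximation holds in total variation.
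\end{abstract}

\section{Introduction and main results}

A unit eigenvector of the Gaussian Orthogonal Ensemble is a uniform point of the sphere. Its rescaled coordinates are therefore asymptotically normal, in agreement with the law proposed by Porter and Thomas \cite{PT}. The speed of this convergence is also classical: for a fixed number of coordinates, the distance to the Gaussian law is of order $N^{-1}$ \cite{DF}.

For Wigner matrices, normality of eigenvector entries was first proved under moment matching conditions \cite{KYa,TV}. Bourgade and Yau \cite{BY} removed these conditions by means of the eigenvector moment flow, and Marcinek and Yau \cite{MY} treated several directions at once in the bulk. The largest entries of eigenvectors have since been described in \cite{BL22,BBS,BL26,Osm}.

The closest work to the present one is that of Benigni and Lopatto \cite{BL26}. They prove joint normality of finitely many projections throughout the spectrum, for smooth test functions and with an unspecified polynomial rate \cite[Theorem 1.2]{BL26}. When the entries have smooth densities they obtain the rate $N^{-1/2+\kappa}$ in Kolmogorov distance \cite[Theorem 1.7]{BL26}. They also give an example, with a delocalized direction and a nonzero third moment, in which the error is at least $N^{-1/2-\kappa}$, and they leave open whether coordinate directions converge faster \cite[Appendix B]{BL26}.

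We show that the whole error of order $N^{-1/2}$ is an explicit change of covariance, that what remains is $O(N^{-1+\kappa})$, and that none of this requires smoothness.

\subsection{Main results}

\begin{definition}[Generalized Wigner matrix]\label{def:wigner}
A real symmetric $N\times N$ matrix $W$ is a generalized Wigner matrix if the entries $(w_{ij})_{i\le j}$ are independent and centered, and
\[
\sum_{i}\E w_{ij}^2=1,\qquad \frac cN\le \E w_{ij}^2\le \frac CN,\qquad \E|w_{ij}|^r\le C_rN^{-r/2}\quad\text{for all }r\in\mathbb N .
\]
Its matrix of third moments is $K=K(W)=(\E w_{ij}^3)_{i,j}$. Note that $\|K\|\le CN^{-1/2}$.
\end{definition}

Let $\lambda_1\le\dots\le\lambda_N$ be the eigenvalues of $W$ and $(\bu_k)$ any measurable choice of orthonormal eigenvectors. We put $\bv_k=\sqrt N\sigma_k\bu_k$, where the $\sigma_k$ are independent uniform signs, independent of $W$. Let $\rho$ be the semicircle law on $[-2,2]$ and define $\gamma_k\in[-2,2]$ by $\rho([-2,\gamma_k])=k/N$. Given distinct indices $k_1,\dots,k_p$ and deterministic unit vectors $\bq_{i\alpha}$, $1\le i\le p$, $1\le\alpha\le a_i$, set $Q=\sum_i a_i$ and
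\[
X_N=\big(\scp{\bq_{i\alpha}}{\bv_{k_i}}\big)_{i,\alpha}\in\R^Q .
\]
Let $G_N$ be the centered Gaussian vector with covariance $\delta_{ij}\scp{\bq_{i\alpha}}{\bq_{j\beta}}$. Let $\widehat G_N$ be the centered Gaussian vector, defined for large $N$, with covariance
\begin{equation}\label{eq:cov}
\E\big[\widehat G_{i\alpha}\widehat G_{j\beta}\big]
=\delta_{ij}\big\langle \bq_{i\alpha},\big(\Id+(\gamma_{k_i}^3-2\gamma_{k_i})K\big)\bq_{j\beta}\big\rangle .
\end{equation}
The Kolmogorov distance is $\dd_{\rm K}(X,X')=\sup_{\by}|\Pb(X\le\by)-\Pb(X'\le \by)|$, with coordinatewise inequalities. A set is \emph{semialgebraic of complexity at most $M$} if it is a Boolean combination of at most $M$ polynomial inequalities of degree at most $M$. We call a function \emph{$M$-admissible} if it is the indicator of such a set, or if it is $M$-Lipschitz and bounded by $M$.

\begin{theorem}\label{thm:main}
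Let $W$ be a generalized Wigner matrix and fix $Q$, $M$ and $\kappa>0$. There is a constant $C$ such that, uniformly in the indices and in the unit vectors,
\[
\dd_{\rm K}(X_N,\widehat G_N)\le CN^{-1+\kappa}.
\]
More generally, $|\E h(X_N)-\E h(\widehat G_N)|\le CN^{-1+\kappa}$ for every $M$-admissible function $h$.
\end{theorem}

This strengthens \cite[Theorem 1.2]{BL26} and, for fixed $Q$, \cite[Theorem 1.7]{BL26}. The exponent $1$ cannot be improved by any choice of covariance; see Appendix \ref{app:lower}. For the uncorrected Gaussian vector we obtain the following.

\begin{corollary}\label{cor:entries}
In the setting of Theorem \ref{thm:main}, the following statements hold.
\begin{enumerate}
\item[(i)] If the $\bq_{i\alpha}$ are coordinate vectors, or more generally have at most $\sqrt N$ nonzero coordinates, then $\dd_{\rm K}(X_N,G_N)\le CN^{-1+\kappa}$. The same holds for all directions if $K=0$.
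\item[(ii)] For a single projection $X_N=\scp{\bq}{\bv_k}$,
\[
\dd_{\rm K}(X_N,G_N)=\frac{|(\gamma_k^3-2\gamma_k)\scp{\bq}{K\bq}|}{2\sqrt{2\pi\ee}}+O(N^{-1+\kappa}).
\]
\end{enumerate}
\end{corollary}

Part (i) answers the question on coordinate directions, and part (ii) turns the lower bound of \cite{BL26} into an asymptotic formula.

For discrete entries $X_N$ is discrete, so convergence in total variation needs a further hypothesis. Following \cite[Definition 1.5]{BL26}, we call $W$ \emph{smooth} if the variables $\sqrt Nw_{ij}$ have densities proportional to $\ee^{-V_{ij}}$, with $|V_{ij}^{(r)}(x)|\le C_r(1+|x|)^{C_r}$ for all $r$.

\begin{theorem}\label{thm:tv}
If $W$ is smooth, then in the setting of Theorem \ref{thm:main} we have $\dd_{\rm TV}(X_N,\widehat G_N)\le CN^{-1+\kappa}$.
\end{theorem}

We do not remove the factor $N^\kappa$, and we do not consider complex Hermitian matrices or a number of projections growing with $N$.

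\subsection{Sketch of the proof}

Section \ref{sec:flow} treats matrices with a Gaussian component of size $N^{-\theta}$. Expanded in the eigenbasis of the initial matrix, a projection is conditionally a sum of about $N/2$ independent symmetric terms. Such a sum is Gaussian up to $N^{-1}$, much as for the weighted sums in \cite{KS}, but with a random covariance. We compute the mean of this covariance and bound its variance using the one-particle equation of \cite{BY}. For that equation we prove a homogenization estimate, in the spirit of \cite{BEYY,Bou}, with error $N^{-1/2}$. Applying it twice in succession gives the error $N^{-1}$.

Section \ref{sec:smooth} prepares the removal of the Gaussian component. If $F$ is a sufficiently regular observable, then $\E F$ is a smooth function of the size of this component, and Richardson extrapolation recovers its value at zero to any polynomial accuracy. This takes the place of the reverse heat flow \cite{EPRSY,Bou}, which needs densities, and of the high moment matching of \cite{Zha}, which needs many points in the support. However, $h(X_N)$ is far from regular, since $h$ may jump and eigenvectors are singular at small gaps. We therefore write it as a function of smooth coordinates attached to bounded clusters of eigenvalues. We show that the Fourier transform of their law is negligible at frequencies between $N^{C\eps}$ and $N^{1-C\eps}$. Above frequency $N^{1/2}$ this requires the absence of arithmetic structure, which we prove with the net method of \cite{RV,Ver,NTV}. The results are assembled in Section \ref{sec:proofs}.

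\section{Second-order analysis of the Dyson vector flow}\label{sec:flow}

Throughout, $N$ is large and estimates are uniform over generalized Wigner matrices with given constants. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has probability $O(N^{-D})$ for every $D$. We discard such complements without comment when integrating variables with polynomially bounded moments. Write $G(z)=(W-z)^{-1}$ with $z=E+\ii\eta$, let $m$ be the Stieltjes transform of $\rho$, and set
\[
\delta_k=N^{-2/3}\min(k,N+1-k)^{-1/3},\qquad \Psi(z)=\sqrt{\frac{\Im m(z)}{N\eta}}+\frac1{N\eta}.
\]
We use the elementary bounds, valid for $1\le L\le N^{1/10}$,
\begin{equation}\label{eq:elem}
|\gamma_i-\gamma_j|\ge c|i-j|^{2/3}(\delta_i+\delta_j),\qquad
\frac c{N\delta_k}\le\Im m(\gamma_k+\ii L\delta_k)\le\frac{CL}{N\delta_k},
\end{equation}
together with rigidity, delocalization and the local laws.

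\begin{theorem}[\cite{EYY,EKYY,BEKYY,AEK}]\label{thm:local}
Fix $\xi>0$, deterministic unit vectors $\bx,\by$ and numbers $|t_b|\le1$. W.o.p., for all $k$, $|E|\le10$ and $N^{-1+\xi}\le\eta\le10$,
\begin{gather}
|\lambda_k-\gamma_k|\le N^\xi\delta_k,\qquad \scp{\bx}{\bu_k}^2\le N^{-1+\xi},\qquad |\scp{\bx}{(G(z)-m(z))\by}|\le N^\xi\Psi(z),\label{eq:local}\\
\Big|\frac1N\sum_bt_b(G_{bb}(z)-m(z))\Big|\le\frac{N^\xi}{N\eta}.\label{eq:avg}
\end{gather}
\end{theorem}

Let $U_n$ be the orthonormal polynomials of $\rho$, so that $U_3(x)=x^3-2x$. The correction in \eqref{eq:cov} comes from the next lemma, proved in Appendix \ref{app:mean}. Third cumulant terms of this kind are familiar from finite rank deformations \cite{PRS,KYb}.

\begin{lemma}\label{lem:global}
There is an absolute constant $r$ such that, for $\xi>0$, smooth $\varphi$ supported in $[-3,3]$ and deterministic unit vectors $\bx,\by$, the variable $A=\scp{\bx}{\varphi(W)\by}-\scp\bx\by\int\varphi\,\dd\rho$ satisfies
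\[
|A|\le N^{-\frac12+\xi}\|\varphi\|_{C^r}\ \text{ w.o.p.},\qquad
\Big|\E A-\scp{\bx}{K\by}\int\varphi U_3\,\dd\rho\Big|\le N^{-1+\xi}\|\varphi\|_{C^r}.
\]
\end{lemma}

Let $\sQ$ be an $N\times R$ matrix whose columns form an orthonormal basis of the span of the $\bq_{i\alpha}$. Then $X_N$ is a bounded linear image of
\[
Z(W)=(\sQ^\top\bv_{k_a})_{1\le a\le p}\in\R^{pR}.
\]
The vector $\widehat G_N$ is the same image of $\mathcal N(0,\Sigma(W))$, where $\Sigma(W)$ is block diagonal with blocks $\Id_R+U_3(\gamma_{k_a})\sQ^\top K(W)\sQ$. Let $\Xi$ be a GOE matrix with variances $(1+\delta_{ij})/(N+1)$, which makes it a generalized Wigner matrix. The goal of this section is the following.

\begin{theorem}\label{thm:dyn}
There is $C=C(p,R)$ with the following property. Let $\theta>0$ and $t\asymp N^{-\theta}$, let $H_0$ be a generalized Wigner matrix independent of $\Xi$, and let $H_t=\ee^{-t/2}H_0+\sqrt{1-\ee^{-t}}\,\Xi$. Then
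\[
\dd_{\rm TV}\big(Z(H_t),\mathcal N(0,\Sigma(H_t))\big)\le t^{-C}N^{-1}.
\]
\end{theorem}

We may assume that $\theta$ is small, since otherwise the bound is trivial. Replacing $(H_0,t)$ by $(H_{t/2},t/2)$, we may also assume that $H_0$ has simple spectrum. In this section $A=O_*(B)$ means that $|A|\le t^{-C}B$ w.o.p., with $C=C(p,R)$. This absorbs the factors $N^\xi$.

We realize $(H_s)$ as the matrix Ornstein--Uhlenbeck process. Each $H_s$ is a generalized Wigner matrix, with $K(H_s)=\ee^{-3s/2}K(H_0)$. By \cite[Section 2]{BY}, the eigenvalues never collide, and with independent standard Brownian motions $B_i$ and $B_{ij}=B_{ji}$,
\begin{gather*}
\dd\lambda_i=\sqrt{\tfrac2{N+1}}\,\dd B_i+b_i\,\dd s,\qquad b_i=\frac1{N+1}\sum_{j\ne i}\frac1{\lambda_i-\lambda_j}-\frac{\lambda_i}2,\\
\dd\bu_i=\sum_{j\neq i}\frac{\bu_j\circ\dd B_{ij}}{\sqrt{N+1}\,(\lambda_i-\lambda_j)}.
\end{gather*}
Let $\E_\lambda$ denote expectation given $H_0$ and the eigenvalue path. For two columns $\bq,\bq'$ of $\sQ$, It\^o's formula shows that
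\begin{equation}\label{eq:f}
f_i(s)=\E_\lambda\big[\scp{\bq}{\bv_i(s)}\scp{\bq'}{\bv_i(s)}\big]-\scp{\bq}{\bq'}
\end{equation}
solves the following equation, which contracts the $\ell^\infty$ norm:
\begin{equation}\label{eq:heat}
\partial_sf_i=(\mathscr Bf)_i:=\sum_{j\ne i}c_{ij}(f_j-f_i),\qquad c_{ij}=\frac1{(N+1)(\lambda_i-\lambda_j)^2}.
\end{equation}

\subsection{The mean of the covariance}

The continuous analogue of $\mathscr B$ is
\[
\mathscr K\varphi(x)=\int\varphi[x,x,y]\,\rho(\dd y)-\frac x2\varphi'(x),
\]
where the brackets denote a divided difference. It satisfies $\mathscr KU_n=-\frac n2U_n$. Its heat kernel is the free Mehler kernel (see \cite{Bia}): with $a=\ee^{-s/2}$,
\[
p_s(x,y)=\sum_{n\ge0}a^nU_n(x)U_n(y)=\frac{1-a^2}{a^2(x-y)^2+(1-a)^2\big((1+a)^2-axy\big)}.
\]
Let $I=[-2-t^5,2+t^5]$. For $t^2\le s\le 2t$ and $x,y\in I$, these formulas give $\partial_sp_s=\mathscr Kp_s$ in either variable, the semigroup property with respect to $\rho$, and
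\begin{equation}\label{eq:mehler}
0\le p_s(x,y)\le\frac{2s}{(x-y)^2},\qquad \int p_s(x,y)\rho(\dd y)=1,\qquad \|p_s\|_{C^r(I^2)}\le t^{-C_r}.
\end{equation}

\begin{lemma}\label{lem:hom}
Let $f$ solve \eqref{eq:heat}, with $f(0)$ independent of the Brownian motions and $\|f(0)\|_\infty\le1$. Set $P_s(x)=\frac1N\sum_jp_s(x,\lambda_j(0))f_j(0)$. Then, for $0\le s\le t$ and $t^2\le\tau\le t$,
\begin{align}
\sup_{x\in I}\Big|\frac1N\sum_jp_\tau(x,\lambda_j(s))f_j(s)-P_{s+\tau}(x)\Big|&=O_*(N^{-1}),\label{eq:weak}\\
\max_k|f_k(t/2)-P_{t/2}(\gamma_k)|&=O_*(N^{-1/2}).\label{eq:strong}
\end{align}
\end{lemma}

\begin{proof}
We stop the process when $|\lambda_i-\gamma_i|\le t^{-1}\delta_i$ first fails for some $i$. By rigidity on a fine time grid and Weyl's inequality, w.o.p.\ this does not happen before time $t$. Until then, the empirical average of a function $\varphi$ is $\int\varphi\,\dd\rho+O(\|\varphi\|_{C^1(I)}/(tN))$. Hence
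\begin{equation}\label{eq:consist}
\begin{aligned}
(\mathscr B\varphi(\lambda))_i+\varphi'(\lambda_i)b_i
&=\frac1{N+1}\sum_{j\ne i}\varphi[\lambda_i,\lambda_i,\lambda_j]-\frac{\lambda_i}2\varphi'(\lambda_i)\\
&=\mathscr K\varphi(\lambda_i)+O\big(\|\varphi\|_{C^3(I)}/(tN)\big).
\end{aligned}
\end{equation}
Apply It\^o's formula to $u\mapsto\frac1N\sum_jp_{\tau+s-u}(x,\lambda_j(u))f_j(u)$. By the symmetry of $\mathscr B$ and \eqref{eq:consist}, the drift is $O(t^{-C}N^{-1})$. The quadratic variation is $O(t^{-C}N^{-2})$. This proves \eqref{eq:weak} for each $x$, and a grid in $x$ gives the supremum.

To prove \eqref{eq:strong}, let $g_i=f_i-P_s(\lambda_i)$ for $s\in[t/4,t/2]$. By \eqref{eq:consist},
\[
\dd g_i=\big((\mathscr Bg)_i-2P_s'(\lambda_i)b_i+O(t^{-C}N^{-1})\big)\dd s-\sqrt{\tfrac2{N+1}}P_s'(\lambda_i)\dd B_i .
\]
Fix an integer $r\ge1$ and put $\mathcal E=\sum_{i<j}c_{ij}(g_i-g_j)(g_i^{2r-1}-g_j^{2r-1})$, a sum of nonnegative terms. The drift of $\frac1{2r}\sum_i g_i^{2r}$ is at most
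\begin{equation}\label{eq:drift}
-\mathcal E-2\sum_ig_i^{2r-1}P_s'(\lambda_i)b_i+C_r\frac{t^{-C}}N\sum_i\big(|g_i|^{2r-1}+g_i^{2r-2}\big).
\end{equation}

We write $b_i$ in divergence form. Let $x_1<\dots<x_N$ be the zeros of the Hermite polynomial $\mathrm{He}_N(\sqrt{N+1}\,x)$. They satisfy Stieltjes' relation $\frac1{N+1}\sum_{j\neq i}(x_i-x_j)^{-1}=x_i/2$, as well as $|x_i-\gamma_i|\le C\delta_i$ and $x_{i+1}-x_i\ge c\delta_i$; see \cite{Sze,DKMVZ}. In particular they obey the first bound in \eqref{eq:elem}. Thus $b_i=\sum_{j\ne i}J_{ij}+(x_i-\lambda_i)/2$, where
\[
J_{ij}=-J_{ji}=\frac1{N+1}\Big(\frac1{\lambda_i-\lambda_j}-\frac1{x_i-x_j}\Big),\qquad
|J_{ij}|\le\frac{t^{-C}|i-j|^{-2/3}}{N|\lambda_i-\lambda_j|}.
\]
It follows that $\sum_jJ_{ij}^2/c_{ij}\le t^{-C}N^{-1}$ and $\sum_j|\lambda_i-\lambda_j||J_{ij}|\le t^{-C}N^{-2/3}$. By antisymmetry,
\[
\sum_{i\ne j}g_i^{2r-1}P_s'(\lambda_i)J_{ij}
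=\sum_{i<j}J_{ij}\Big[(g_i^{2r-1}-g_j^{2r-1})P_s'(\lambda_i)+g_j^{2r-1}\big(P_s'(\lambda_i)-P_s'(\lambda_j)\big)\Big].
\]
We use $|g_i^{2r-1}-g_j^{2r-1}|\le 2r|g_i-g_j|(g_i^{2r-2}+g_j^{2r-2})$ and Cauchy--Schwarz on the first term. This shows that \eqref{eq:drift} is at most
\[
-\tfrac12\mathcal E+C_rt^{-C}\sum_i\big(N^{-2/3}|g_i|^{2r-1}+N^{-1}g_i^{2r-2}\big).
\]

Take $\tau=t^2$. By \eqref{eq:weak} and the semigroup property, $\frac1N\sum_jp_\tau(x,\lambda_j)g_j=O_*(N^{-1})$ uniformly in $x\in I$. By \eqref{eq:mehler}, $c_{ij}\ge p_\tau(\lambda_i,\lambda_j)/(4\tau N)$. Therefore
\[
\mathcal E\ge\frac1{4\tau}\sum_ig_i^{2r-1}\frac1N\sum_jp_\tau(\lambda_i,\lambda_j)(g_i-g_j)
\ge\frac1{8\tau}\sum_ig_i^{2r}-O_*(N^{-1})\sum_i|g_i|^{2r-1}.
\]
By Young's inequality, at each time the drift of $\sum_ig_i^{2r}$ is w.o.p.\ at most $-c\tau^{-1}\sum_ig_i^{2r}+C_rN(t^{-C}N^{-1/2})^{2r}$, with $C$ independent of $r$. Before the stopping time it is always bounded above by a power of $N$. Since $t/\tau$ is a positive power of $N$, Gronwall's lemma bounds the expectation of $\sum_ig_i(t/2)^{2r}$, on the event that we have not stopped, by $C_rN(t^{-C}N^{-1/2})^{2r}$. As $r$ is arbitrary, $\|g(t/2)\|_\infty=O_*(N^{-1/2})$. Rigidity allows us to replace $\lambda_k$ by $\gamma_k$.
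\end{proof}

\begin{corollary}\label{cor:mean}
For $f$ as in \eqref{eq:f} we have $\|f(t/2)\|_\infty=O_*(N^{-1/2})$ and
\[
\E f_k(t)=U_3(\gamma_k)\scp{\bq}{K(H_t)\bq'}+O(t^{-C}N^{-1}).
\]
\end{corollary}

\begin{proof}
Here $\|f(0)\|_\infty=O_*(1)$ and, by rigidity,
\[
P_s(x)=\scp{\bq}{p_s(x,H_0)\bq'}-\scp{\bq}{\bq'}+O_*(N^{-1}).
\]
We apply Lemma \ref{lem:global} to $p_s(x,\cdot)$, smoothly cut off inside $I$. With \eqref{eq:strong}, it gives the first claim. Now restart the flow at time $t/2$ and apply \eqref{eq:strong} to the initial datum $f(t/2)$, which has size $O_*(N^{-1/2})$. Using also \eqref{eq:weak}, we get
\[
f_k(t)=\frac1N\sum_jp_{t/2}(\gamma_k,\lambda_j(t/2))f_j(t/2)+O_*(N^{-1})=P_t(\gamma_k)+O_*(N^{-1}).
\]
By Lemma \ref{lem:global}, the right side has expectation $\ee^{-3t/2}U_3(\gamma_k)\scp{\bq}{K(H_0)\bq'}+O(t^{-C}N^{-1})$.
\end{proof}

\subsection{The fluctuations of the covariance}

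Let $O_{ij}(s,s')=\scp{\bu_i(s)}{\bu_j(s')}$.

\begin{lemma}\label{lem:overlap}
For $s\in\{0,t/2\}$ we have $\max_{i,k}O_{ik}(s,t)^2=O_*(N^{-1})$.
\end{lemma}

\begin{proof}
In the eigenbasis of $H_s$, the matrix $H_t$ has the form $a\diag(\mu)+\sqrt{1-a^2}\,\Xi$, where $\mu=\lambda(s)$ and $1-a\asymp t$. Let $G$ be its resolvent in this basis at $z=\gamma_k+\ii\eta$, with $\eta=t^{-6}\delta_k$, so that $\Psi\le Ct^3$. Let $G^{(i)}$ be the resolvent of the $i$-th minor and $\mathbf g$ the $i$-th column of $\Xi$ without its diagonal entry. Schur's formula reads
\[
1/G_{ii}=a\mu_i+\sqrt{1-a^2}\,\Xi_{ii}-z-(1-a^2)\scp{\mathbf g}{G^{(i)}\mathbf g}.
\]
Gaussian concentration, interlacing and \eqref{eq:avg} for $H_t$ give $\scp{\mathbf g}{G^{(i)}\mathbf g}=m+O(N^\xi\Psi)$ w.o.p. Since $z=-m-1/m$ and $|m|\le1$, for all real $\vartheta$ we have
\[
|-2a\cos\vartheta-z-(1-a^2)m|=|am-\ee^{\ii\vartheta}|\,|am-\ee^{-\ii\vartheta}|/|m|\ge(1-a)^2 .
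\]
As $|\mu_i|\le 2+N^{-1/2}$, we obtain $|G_{ii}|\le Ct^{-2}$ w.o.p. Hence, by \eqref{eq:elem},
\[
\Im G_{ii}\le Ct^{-4}(\eta+\Im m+N^\xi\Psi)\le t^{-C}/(N\delta_k).
\]
Finally, $O_{ik}^2\le2\eta\Im G_{ii}$ by rigidity.
\end{proof}

\begin{lemma}\label{lem:var}
For $f$ as in \eqref{eq:f} and all $k,l$,
\[
\E\Big(\sum_if_i(0)O_{ik}(0,t)O_{il}(0,t)\Big)^2\le t^{-C}N^{-1}.
\]
\end{lemma}

\begin{proof}
Under $\E_\lambda$, the matrices $O(s,s')$ are the flow of a linear Stratonovich equation with deterministic coefficients. Thus $O(s,t)=O(s,s')O(s',t)$ with independent factors. Moreover, as $s$ decreases, $O(s,t)$ is a diffusion with generator $\frac12\sum_{i<j}c_{ij}(s)\mathscr X_{ij}^2$, where $\mathscr X_{ij}$ generates the rotation of rows $i$ and $j$. Let $\psi(s),\psi'(s)$ be its columns $k$ and $l$. The generator maps $(\psi_i\psi_i')_i$ to $\mathscr B(\psi\psi')$. Hence $\mathsf M(s)=\sum_if_i(s)\psi_i(s)\psi_i'(s)$ is a backward martingale, and
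\[
\E_\lambda(\mathsf M(0)-\mathsf M(t/2))^2=\int_0^{t/2}\sum_{i<j}c_{ij}(f_i-f_j)^2\,\E_\lambda(\psi_i\psi_j'+\psi_j\psi_i')^2\,\dd s .
\]
The conditional law of $O(t/2,t)$ is invariant under conjugation by diagonal sign matrices. For $s\le t/2$, Khintchine's inequality applied to $\psi(s)=O(s,t/2)\psi(t/2)$ therefore gives
\[
\E_\lambda\psi_i(s)^4\le3\,\E_\lambda\max_{j}O_{jk}(t/2,t)^4=O_*(N^{-2}),
\]
and likewise for $\psi'$. The energy identity for \eqref{eq:heat} gives
\[
\int_0^{t/2}\sum_{i<j}c_{ij}(f_i-f_j)^2\dd s\le\|f(0)\|_2^2=O_*(N).
\]
It remains to note that $|\mathsf M(t/2)|\le\|f(t/2)\|_\infty=O_*(N^{-1/2})$.
\end{proof}

\subsection{A conditional central limit theorem}

\begin{proof}[Proof of Theorem \ref{thm:dyn}]
Put $a=\ee^{-t/2}$, $\mu=\lambda(0)$, $O=O(0,t)\diag(\sigma)$ and $\widetilde H=O\diag(\lambda(t))O^\top$. The matrix $\widetilde H$ is $H_t$ written in the eigenbasis of $H_0$. Given $H_0$ and $\lambda(t)$, the matrix $O$ has a density with respect to Haar measure, proportional to
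\begin{equation}\label{eq:bingham}
\exp\Big(\frac{(N+1)a}{2(1-a^2)}\Tr\big(\diag(\mu)\widetilde H\big)\Big).
\end{equation}
Split the indices into blocks $\{2b-1,2b\}$ and let $\mathrm{SO}(2)$ act on the corresponding two rows of $O$. If $N$ is odd, the last row forms a block acted on by $\pm1$. Let $\mathcal F$ be generated by $H_0$, $\lambda(t)$ and the orbit of $O$ under the product of these groups.

The exponent in \eqref{eq:bingham} is a sum over blocks. Hence, given $\mathcal F$, the rotation angles are independent, with densities proportional to $\exp(A_b\cos(2\vartheta-\vartheta_b))$, and the possible last sign is uniform. Here $|A_b|$ is at most $CNt^{-1}|\mu_{2b}-\mu_{2b-1}|$ times the eigenvalue gap of the $b$-th diagonal block of $\widetilde H$. That gap is $O_*(N^{-1/2})$, so $A_b=O_*(N^{-1/6})$. We have
\[
Z=\sum_bZ_b,\qquad Z_b=\sum_{j\text{ in block }b}\big(O_{jk_i}\sqrt N\sQ^\top\bu_j(0)\big)_{1\le i\le p}.
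\]
Given $\mathcal F$, the $Z_b$ are independent and symmetric. By Lemma \ref{lem:overlap}, w.o.p.\ $|Z_b|^2\le\nu:=t^{-C}N^{-1}$ on the whole orbit.

Let $V=\E[ZZ^\top|\mathcal F]=\E[\sum_bZ_bZ_b^\top|\mathcal F]$. By Corollary \ref{cor:mean} and the independence of the signs $\sigma_k$,
\[
\E V=\Sigma(H_t)+O(t^{-C}N^{-1}).
\]
Each entry of $\sum_bZ_bZ_b^\top-\Id$ is, up to sign, the variable of Lemma \ref{lem:var} plus the sum over $b$ of the cross terms between rows $2b-1$ and $2b$. These cross terms are $O_*(N^{-1})$. They are orthogonal in $L^2$, because \eqref{eq:bingham} is invariant under sign changes of the rows. By Jensen's inequality,
\begin{equation}\label{eq:V}
\E\|V-\Id\|^2\le t^{-C}N^{-1}.
\end{equation}

We now work on the $\mathcal F$-measurable event where $|A_b|\le1$ and $|Z_b|^2\le\nu$ for all $b$, and $\|V-\Id\|\le\frac12$. Its complement has probability at most $t^{-C}N^{-1}$. Let $\phi(y)$ be the conditional characteristic function of $Z$. By symmetry of the summands,
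\[
\phi(y)=\ee^{-y^\top Vy/2}\big(1+O(\nu|y|^4)\big)\qquad\text{for }|y|\le\nu^{-1/4}.
\]
For a block of size two, $y\cdot Z_b=r_b\cos(\vartheta-\vartheta_b')$, where $r_b^2\le\nu|y|^2$ and $\sum_br_b^2\ge|y|^2/3$. The corresponding factor of $\phi$ has modulus at most $1-c\min(1,r_b^2)$, and at most $Cr_b^{-1/2}$ by stationary phase. So it is at most $(1+r_b^2)^{-c}$. By concavity of the logarithm, $|\phi(y)|\le(1+\nu|y|^2)^{-c/\nu}$ for all $y$.

By Fourier inversion, the conditional density of $Z$ differs from that of $\mathcal N(0,V)$ by $O(\nu)$ uniformly. By Bernstein's inequality, both laws give negligible mass to $\{|Z|>t^{-1}\}$. Their total variation distance is thus at most $t^{-C}N^{-1}$.

Finally, the measure $\mathcal N(0,V)$ differs from its first order Taylor expansion at $V=\Id$ by $O(\|V-\Id\|^2)$ in total variation. By \eqref{eq:V}, its expectation is within $t^{-C}N^{-1}$ of $\mathcal N(0,\E V)$, and hence of $\mathcal N(0,\Sigma(H_t))$.
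\end{proof}

\section{Smoothing of eigenvector observables}\label{sec:smooth}

Fix a small $\eps>0$. In this section \emph{a constant $C$ in an exponent $C\eps$ depends only on $p$ and $R$}. Multiplicative constants may also depend on $\eps$ and on the other fixed parameters.

Let $\mathcal V$ consist of the coordinate vectors, the columns of $\sQ$, and a bounded number of further vectors of norm at most $2$, to be chosen below. Let $\Af$ be the set of symmetric matrices that satisfy \eqref{eq:local} with $\xi=\eps$ for all $\bx,\by\in\mathcal V$. A \emph{neighbor} of $W$ is a matrix obtained by changing a bounded number of entries by at most $N^{-1/2+\eps/10}$.

W.o.p., all neighbors of $W$ lie in $\Af$. Indeed, apply Theorem \ref{thm:local} with $\xi=\eps/10$. For $\eta\ge N^{-1+\eps/2}$, a resolvent expansion shows that $\scp{\bx}{G\by}$ changes by $O(N^{-1/2+\eps/10})=O(N^{\eps/10}\Psi)$. Delocalization follows from $\scp{\bx}{\bu_k}^2\le\eta\Im\scp{\bx}{G(\lambda_k+\ii\eta)\bx}$. First order perturbation theory along the segment then shows that eigenvalues move by $O(N^{-3/2+2\eps})$.

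\begin{definition}
Let $\Lambda\ge1$. A smooth function $F$ of a symmetric matrix is $\Lambda$-regular if, for every multi-index $\beta$, the derivative $\partial^\beta F$ in the entries is bounded by a power of $N$ everywhere, and by $C_\beta\Lambda^{|\beta|}$ on $\Af$.
\end{definition}

The main result of this section is the following.

\begin{proposition}\label{prop:smooth}
Let $h$ be an $M$-admissible function on $\R^{pR}$. There is an $N^{C\eps}$-regular function $F$, depending on independent auxiliary randomness but not on the law of $W$, such that every generalized Wigner matrix $W$ satisfies
\[
|\E h(Z(W))-\E F(W)|\le N^{-1+C\eps}.
\]
\end{proposition}

We first record some bounds for $H\in\Af$. Let $|z-\gamma_k|\le N^{3\eps}\delta_k$ and $0<g\le\delta_k$. By \eqref{eq:elem}, $|\lambda_j-z|\ge c|j-k|^{2/3}\delta_k$ whenever $|j-k|\ge N^{5\eps}$. Hence
\begin{equation}\label{eq:sum}
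\sum_{j:\,|\lambda_j-z|\ge g}|\lambda_j-z|^{-2}\le N^{6\eps}g^{-2}.
\end{equation}
Put $z_k=\gamma_k+\ii N^{2\eps}\delta_k$ and $m_k=m(z_k)$, so that $|m_k|\asymp1$. We use \eqref{eq:local} at $z_k$, and bound $G(z)-G(z_k)$ by its spectral decomposition, delocalization and \eqref{eq:sum}. This gives, for $\bx,\by\in\mathcal V$,
\begin{equation}\label{eq:res}
|\scp{\bx}{G(z)\by}-m_k\scp\bx\by|\le\frac{N^{C\eps}}{Ng}\qquad\text{if }\dist(z,\operatorname{Spec}H)\ge g .
\end{equation}
The smoothed counting function $\mathsf n(E,\eta)=\eta\Im\Tr G(E+\ii\eta)$ satisfies, for $|E-\gamma_k|\le N^{2\eps}\delta_k$,
\begin{equation}\label{eq:count}
\tfrac12\#\{j:|\lambda_j-E|\le\eta\}\le\mathsf n(E,\eta)\le\#\{j:|\lambda_j-E|<g\}+N^{6\eps}\eta^2g^{-2}.
\end{equation}
The first inequality holds for every $H$. Each derivative of $\Tr G$ is a sum of products of one entry of $G^2$ and some entries of $G$. By \eqref{eq:sum} and \eqref{eq:res}, a smooth step function of $\mathsf n(E,\eta)$ is therefore $N^{C\eps}$-regular when $\eta\asymp N^{-C'\eps}\delta_k$.

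\subsection{Extrapolation}

Fix a large constant $A_0$. For each entry $e$, let $\hat w_e$ be the centered two-valued variable with variance $\E w_e^2-\E\Xi_e^2/A_0\asymp N^{-1}$ and third moment $\E w_e^3$. It is $O(N^{-1/2})$. Let $W_t$ have independent entries $\tilde w_e+\sqrt t\,\Xi_e$, where $\tilde w_e$ equals $\hat w_e$ with probability $A_0t$ and $w_e$ otherwise. Then $W_0=W$, and the entries of $W_t$ and $W$ have the same first three moments. Moreover, $W_t=\sqrt{1-t}\,H_0+\sqrt t\,\Xi$ for a generalized Wigner matrix $H_0$, whose constants are uniform in small $t$.

\begin{lemma}\label{lem:extra}
Let $F$ be $\Lambda$-regular with $\Lambda\le N^{1/10}$, and let $t=N^{-\eps}\Lambda^{-4}$. For every fixed $r$,
\[
\E F(W)=\sum_{i=1}^r(-1)^{i+1}\binom ri\E F(W_{it})+O(N^{-r\eps}).
\]
\end{lemma}

\begin{proof}
For a function $\varphi$ of the entry $e$, set
\[
\ell_{e,s}(\varphi)=(1-A_0s)\E\varphi(w_e+\sqrt s\,\Xi_e)+A_0s\,\E\varphi(\hat w_e+\sqrt s\,\Xi_e).
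\]
Let $j\ge1$. By the heat equation, $\partial_s^j\ell_{e,s}(\varphi)$ is a combination, with bounded coefficients, of expectations of $N^{-i}\varphi^{(2i)}$ for $i\in\{j-1,j\}$. It vanishes on cubic polynomials, so we may subtract from $\varphi$ its cubic Taylor polynomial at $0$. Taylor's formula then gives
\[
\partial_s^j\ell_{e,s}(\varphi)=\sum_{i=4}^{\max(4,2j)}\int\varphi^{(i)}\dd\pi_i .
\]
Here the signed measure $\pi_i$ has total variation $O(N^{-i/2})$, of which $O(N^{-D})$ lies outside $|x|\le N^{-1/2+\eps/20}$.

By Leibniz' rule, $\partial_s^r\E F(W_s)$ is a sum over $q\le r$ of $O(N^{2q})$ terms in which $q$ distinct entries are differentiated. Since neighbors of $W_s$ lie in $\Af$ w.o.p., each such term is $O((N^{-2}\Lambda^4)^q)$. Hence $|\partial_s^r\E F(W_s)|\le C_r\Lambda^{4r}$. The $r$-th finite difference with step $t$ is thus $O(t^r\Lambda^{4r})$.
\end{proof}

\subsection{Clusters and charts}

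\begin{lemma}\label{lem:cluster}
There are an absolute constant $A$ and an integer $n=n(\eps)$ such that, for each $k$, with probability $1-O(N^{-2})$ at most $n$ eigenvalues of $W$ lie within $N^{-A\eps}\delta_k$ of $\lambda_k$.
\end{lemma}

\begin{proof}
We first consider $W_s=H'+\sqrt s\,\Xi$ with $s\ge N^{-1/4}$. Fix $\ell$, and let $\Delta=\lambda_{j+\ell}-\lambda_{j-\ell+1}+N^{-2}$ for some $\ell\le j\le N-\ell$. We claim that, with an absolute constant $C$,
\begin{equation}\label{eq:repulsion}
\E\Delta^{-\ell^2}\le(N^{C\eps}/\delta_j)^{\ell^2}.
\end{equation}
Related bounds follow from the monotonicity of gaps in \cite{MV}, but we need one that loses no power of $s$.

Given $H'$, the ordered eigenvalues have a density proportional to
\[
\prod_{i<i'}(\lambda_{i'}-\lambda_i)\,\ee^{-\frac{N+1}{4s}|\lambda|^2+\mathcal I(\lambda)},\qquad
\mathcal I(\lambda)=\log\int\ee^{\frac{N+1}{2s}\Tr(H'U\diag(\lambda)U^\top)}\dd U .
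\]
The function $\mathcal I$ is convex and symmetric, so $\partial_i\mathcal I$ is nondecreasing in $i$. Let $\eta=N^{2\eps}\delta_j$. Take a smooth $0\le\chi\le1$ that equals $1$ within $\eta$ of $\gamma_j$, vanishes beyond distance $2\eta$, and has $|\chi'|\le C/\eta$. Put $B_-=\sum_{i\le j}\chi(\lambda_i)$, $B_+=\sum_{i>j}\chi(\lambda_i)$, $B=B_-+B_+$, and
\[
\phi_i=-B_+\chi(\lambda_i)\quad(i\le j),\qquad \phi_i=B_-\chi(\lambda_i)\quad(i>j).
\]
Then $\sum_i\phi_i=0$ and $\phi\cdot\nabla\mathcal I\ge0$. The density vanishes on the boundary of the ordered region, so integration by parts against $\Delta^{-r}\phi$ gives
\[
\E\Big[\Delta^{-r}\Big(\sum_{i<i'}\frac{\phi_{i'}-\phi_i}{\lambda_{i'}-\lambda_i}+\operatorname{div}\phi-\frac{N+1}{2s}\phi\cdot\lambda-\frac{rB}\Delta\Big)\Big]\le0 .
\]
The integrand is bounded below by $-N^{C_r}$, so we may restrict to $\Af$, where $1\le B\le N^{C\eps}$. Call an eigenvalue near if it is within $4\eta$ of $\gamma_j$, and far otherwise. The terms are estimated as follows.
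\begin{itemize}
\item Near pairs with $i\le j<i'$ contribute nonnegative terms. Each of the $\ell^2$ pairs with $j-\ell<i\le j<i'\le j+\ell$ contributes at least $B/\Delta$.
\item The other near pairs, and $\operatorname{div}\phi$, contribute $O(N^{C\eps}/\eta)$.
\item As $\sum_i\phi_i=0$, a far $\lambda_{i'}$ contributes $O(B^2\eta(\lambda_{i'}-\gamma_j)^{-2})$. By \eqref{eq:sum}, the total is $O(N^{C\eps}/\delta_j)$.
\item For the same reason, $\frac Ns|\phi\cdot\lambda|\le CN^{5/4}B^2\eta\le N^{C\eps}/\delta_j$.
\end{itemize}
Thus $(\ell^2-r)\E\Delta^{-r-1}\le N^{C\eps}\delta_j^{-1}\E\Delta^{-r}+O(N^{-D})$ for $0\le r<\ell^2$, and \eqref{eq:repulsion} follows by iteration.

Now let $\eta=N^{-A\eps}\delta_k$ and $n=4\ell+4$. If the conclusion of the lemma fails and $W\in\Af$, then $\mathsf n(E,2\eta)\ge2\ell+2$ for one of the $N^{C\eps}$ points $E\in\eta\mathbb Z$ within $N^{2\eps}\delta_k$ of $\gamma_k$. We apply Lemma \ref{lem:extra} to a smooth step function of $\mathsf n(E,2\eta)$. It bounds the probability of this event by
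\[
O(N^{-3})+C\max_s\Pb\big(\mathsf n(E,2\eta)\ge2\ell+1\text{ for }W_s\big),
\]
where the maximum is over finitely many $s\ge N^{-C\eps}$. By \eqref{eq:count}, the last event forces $2\ell$ consecutive eigenvalues within $N^{4\eps}\eta$ of $E$. Their middle index $j$ satisfies $|j-k|\le N^{5\eps}$, so $\delta_j\ge cN^{-2\eps}\delta_k$. By \eqref{eq:repulsion}, the probability is $O(N^{5\eps}N^{(C_0-A)\eps\ell^2})$ with $C_0$ absolute. We take $A=C_0+1$ and then $\ell$ large.
\end{proof}

The auxiliary randomness consists of $\lceil3/\eps\rceil$ independent $N\times pn$ matrices with i.i.d.\ $\mathcal N(0,1/N)$ entries. W.o.p., each such matrix $Y$ has entries at most $N^{-1/2+\eps}$, and the singular values of $(\sQ,Y)$ lie in $[\frac12,2]$. If this fails we take $F=0$. Otherwise we condition on these matrices and put their columns in $\mathcal V$.

Let $\eta_a=N^{-(A+4)\eps}\delta_{k_a}$. A \emph{chart} consists of the following choices.
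\begin{enumerate}
\item[(i)] For each $a\le p$, two points $E_a^-<E_a^+$ of $\eta_a\mathbb Z$ within $N^{2\eps}\delta_{k_a}$ of $\gamma_{k_a}$. We denote by $I_1,\dots,I_s$ the connected components of $\bigcup_a[E_a^-,E_a^+]$.
\item[(ii)] Disjoint integer intervals $J_1,\dots,J_s$ of size at most $pn$, with $k_a\in J_l$ whenever $E_a^\pm\in I_l$.
\item[(iii)] For each $l$, a matrix $Y_l$ made of the first $|J_l|$ columns of one of the auxiliary matrices.
\end{enumerate}
There are at most $N^{C\eps}$ charts. For each $l$ we pick some $k_a\in J_l$ and write $\gamma^l,\delta^l,m^l$ for $\gamma_{k_a},\delta_{k_a},m_{k_a}$. Let $\Pi_l=\one_{I_l}(H)$. The \emph{coordinates} of $H$ in the chart are $\sD=(S_l,S_l',S_l'')_{l\le s}$, where
\[
S_l=NY_l^\top\Pi_lY_l,\qquad S_l'=NY_l^\top\Pi_l\frac{H-\gamma^l}{\delta^l}Y_l,\qquad S_l''=N\sQ^\top\Pi_lY_l .
\]
With $S_l,S_l'$ regarded as symmetric matrices, $\sD$ lies in a Euclidean space of bounded dimension.

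Fix a smooth nondecreasing $\vartheta$ with $\vartheta=0$ on $(-\infty,\frac12]$ and $\vartheta=1$ on $[1,\infty)$. Define
\[
\omega(H)=\one\big\{\{j:\lambda_j\in I_l\}=J_l\text{ for all }l\big\}\prod_{a,\pm}\vartheta\big(2-10\,\mathsf n(E_a^\pm,\eta_a)\big)\prod_l\det\vartheta(N^{2\eps}S_l).
\]
Define $\tilde\omega$ in the same way, with $\vartheta(2\,\cdot)$ in place of $\vartheta$. Then $\tilde\omega=1$ on the support of $\omega$. On the support of $\tilde\omega$, the points $E_a^\pm$ are at distance at least $\eta_a$ from the spectrum, and $S_l\ge N^{-2\eps}/4$. The indicator is locally constant wherever the first product is nonzero, so both functions are smooth.

\begin{lemma}\label{lem:cover}
With probability $1-O(N^{-2})$ over $W$ and the auxiliary matrices, $\omega(W)=1$ for some chart.
\end{lemma}

\begin{proof}
On the event of Lemma \ref{lem:cluster}, there are grid points $E_a^-<\lambda_{k_a}<E_a^+$ within $N^{4\eps}\eta_a$ of $\lambda_{k_a}$ and at distance at least $N^{4\eps}\eta_a/(4n)$ from the spectrum. On $\Af$ they satisfy $\mathsf n(E_a^\pm,\eta_a)\le\frac1{10}$ by \eqref{eq:count}, and they determine sets $J_l$ of size at most $pn$. We have $S_l=\Theta_l^\top\Theta_l$, where $\Theta_l$ is the square matrix with rows $\sqrt N\bu_j^\top Y_l$, $j\in J_l$. Given $W$, it is a standard Gaussian matrix for each choice of $Y_l$. Its least singular value is therefore below $N^{-\eps}$ with probability $O(N^{-\eps})$. All choices fail with probability $O(N^{-3})$.
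\end{proof}

\subsection{Decay of the Fourier transform}

Fix a chart and a frequency $\zeta=(\zeta_l,\zeta_l',\zeta_l'')_{l\le s}$, and let $\Phi(H)=\zeta\cdot\sD(H)$. Eigenvalues near the edge respond to one entry less than those in the bulk, so we measure $\zeta$ in the following norm. With $\ba_{l,b}=(\sQ\zeta_l'')^\top\be_b$, set
\[
\Gamma=\Gamma(\zeta)=\Gamma_0+\max_{l,b}|\ba_{l,b}|,\qquad\Gamma_0=\sum_l\frac{|\zeta_l|+|\zeta_l'|+|\zeta_l''|}{N\delta^l}.
\]
Let $b_*$ attain the maximum over $b$, and define the probability weights $\pi_b=\frac1{2N}+\frac12\one_{b=b_*}$. Let $\mathcal Q$ be the span of the columns of $\sQ,Y_1,\dots,Y_s$.

\begin{lemma}\label{lem:grad}
Let $H\in\Af$ belong to the support of $\tilde\omega$, and let $\mathsf M$ be the symmetric matrix with $\dd\Phi=\Tr(\mathsf M\,\dd H)$.
\begin{enumerate}
\item[(a)] For $|\beta|\ge1$ we have $|\partial^\beta\Phi|\le C_\beta N^{C\eps|\beta|}\Gamma$.
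\item[(b)] $\mathsf M=\sum_l\mathsf M_l$, where the entries of $\mathsf M_l$ are at most $N^{C\eps}\Gamma$, and $\dist((H-\gamma^l)\mathsf M_l\be_b,\mathcal Q)\le\Gamma$ for all $b$.
\item[(c)] $\sum_b\pi_b|\mathsf M\be_b|^2\ge N^{1-C\eps}\Gamma^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\oint_l$ denote integration over the circle with diameter $I_l$, and let
\[
B_l(z)=Y_l\Big(\zeta_l+\frac{z-\gamma^l}{\delta^l}\zeta_l'\Big)Y_l^\top+\frac12\big(\sQ\zeta_l''Y_l^\top+Y_l\zeta_l''^\top\sQ^\top\big).
\]
Then
\[
\Phi=-\sum_l\frac N{2\pi\ii}\oint_l\Tr(GB_l)\,\dd z,\qquad \mathsf M=\sum_l\mathsf M_l,\qquad \mathsf M_l=\frac N{2\pi\ii}\oint_lGB_lG\,\dd z .
\]
The circle has length at most $N^{3\eps}\delta^l$. On it, \eqref{eq:res} gives $|G_{bd}|\le N^{C\eps}$. Since $N\delta^l\le N^{1/3}$, it also gives $|Y_l^\top G\be_b|\le N^{C\eps}/(N\delta^l)$ and
\begin{equation}\label{eq:GBG}
(GB_lG)_{bd}=\frac{m^l}2\big(\ba_{l,b}\cdot Y_l^\top G\be_d+\ba_{l,d}\cdot Y_l^\top G\be_b\big)+O\Big(\frac{N^{C\eps}\Gamma_0}{N\delta^l}\Big)=O\Big(\frac{N^{C\eps}\Gamma}{N\delta^l}\Big).
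\end{equation}
This bounds the entries of $\mathsf M_l$. Each further derivative adds one entry of $G$ as a factor, which proves (a).

For (b), write $(H-\gamma^l)GB_lG=B_lG+(z-\gamma^l)GB_lG$. After integration, the first term has range in $\mathcal Q$. The second contributes a column of norm at most $N^{1/2+C\eps}\delta^l\Gamma\le\Gamma$.

For (c), let $i,i'\in J_l$ and $j\notin J:=\bigcup_lJ_l$. Taking residues, with $\Theta_l$ as in Lemma \ref{lem:cover},
\begin{equation}\label{eq:residue}
\scp{\bu_i}{\mathsf M\bu_{i'}}=\frac{(\Theta_l\zeta_l'\Theta_l^\top)_{ii'}}{\delta^l},\qquad
\scp{\bu_j}{\mathsf M\bu_i}=N\frac{\scp{\bu_j}{B_l(\lambda_i)\bu_i}}{\lambda_i-\lambda_j}.
\end{equation}
Let $z=\gamma^l+\ii\eta$ with $\eta=N^{5\eps}\delta^l$. Then $|\lambda_i-\lambda_j|\le3|\lambda_j-z|$ and $N\eta\Im m(z)\ge cN^{5\eps}$. For $\bx$ in the column span of $(\sQ,Y_l)$, the bounds \eqref{eq:local} therefore give
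\[
\sum_{j\notin J}\frac{\scp{\bu_j}{\bx}^2}{(\lambda_i-\lambda_j)^2}\ge\frac{\Im\scp{\bx}{G(z)\bx}}{9\eta}-\frac{CN^\eps|\bx|^2}{N\eta^2}\ge\frac{N^{-C\eps}|\bx|^2}{N(\delta^l)^2}.
\]
By \eqref{eq:residue}, the quantity $N^{C\eps}\delta^l\|\mathsf M\|_{\rm HS}$ thus bounds the norm of $\Theta_l\zeta_l'\Theta_l^\top$, and for $i\in J_l$ the norm of
\[
\sqrt NB_l(\lambda_i)\bu_i=\tfrac12\sQ\zeta_l''\theta_i+Y_l\Big[\Big(\zeta_l+\frac{\lambda_i-\gamma^l}{\delta^l}\zeta_l'\Big)\theta_i+\tfrac12\zeta_l''^\top\sqrt N\sQ^\top\bu_i\Big].
\]
Here the $\theta_i$ are the rows of $\Theta_l$, and $\|\Theta_l^{\pm1}\|\le2N^\eps$. As $(\sQ,Y_l)$ is well conditioned, we obtain in turn that $|\zeta_l'|$, $|\zeta_l''|$ and $|\zeta_l|$ are at most $N^{C\eps}\delta^l\|\mathsf M\|_{\rm HS}$. Hence
\begin{equation}\label{eq:HS}
\|\mathsf M\|_{\rm HS}\ge N^{1-C\eps}\Gamma_0 .
\end{equation}

Next, integrating \eqref{eq:GBG} gives
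\[
\mathsf M_{bd}=-\frac N2\sum_lm^l\big((\Pi_lY_l\ba_{l,b})_d+(\Pi_lY_l\ba_{l,d})_b\big)+O(N^{C\eps}\Gamma_0).
\]
As a vector indexed by $d$, the second term has norm at most $CN^\eps\sum_l|\zeta_l''|\le\sqrt N\,\Gamma_0$. The vectors $N\Pi_lY_l\ba_{l,b}$ are orthogonal, with norms $\sqrt N|\Theta_l\ba_{l,b}|$. Therefore
\[
|\mathsf M\be_{b_*}|\ge\sqrt N\big(cN^{-\eps}(\Gamma-\Gamma_0)-N^{C\eps}\Gamma_0\big).
\]
This proves (c) when $\Gamma\ge N^{(C+2)\eps}\Gamma_0$. Otherwise (c) follows from \eqref{eq:HS}.
\end{proof}

By (a) and the bounds on $\mathsf n$, the functions $\omega$ and $\tilde\omega$ are $N^{C\eps}$-regular. The polynomial bounds outside $\Af$ hold because the contours stay away from the spectrum on their supports.

The next lemma will show that the columns of $\mathsf M$ are far from any lattice associated with the entry distributions. For a fixed row $b$, let
\[
\|u\|_d=\big(1-|\E\ee^{\ii u\sqrt Nw_{bd}}|^2\big)^{1/2},\qquad u\in\R .
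\]

\begin{lemma}\label{lem:net}
Let $\Lambda\ge N^\eps$ and $T>0$ satisfy $\Lambda^{s+3}\max(T,1)\le\sqrt N$, and set $\varkappa=\Lambda^{-s-2}\min(T,1)$. W.o.p.\ the following holds. Suppose that $\bx_1,\dots,\bx_s\in\R^N$ and $\bx=\sum_l\bx_l$ satisfy
\[
\|\bx_l\|_\infty\le T,\qquad\dist((W-\gamma^l)\bx_l,\mathcal Q)\le T,\qquad|\bx|\ge\sqrt N\,T/\Lambda .
\]
Then $\|\bx(d)\|_d>\varkappa$ for at least $N/\Lambda$ indices $d$.
\end{lemma}

\begin{proof}
Note that $T/\varkappa\le\sqrt N/\Lambda$. Suppose that $\|W\|\le3$ and that a counterexample exists. Round the $N\times s$ matrix $(\bx,\bx_2,\dots,\bx_s)$ to $\mathsf X\in\varkappa\mathbb Z^{N\times s}$. Then
\begin{equation}\label{eq:approx}
\|W\mathsf X-\mathsf X\mathsf E-\mathsf Y\|_{\rm HS}\le C\varkappa\sqrt N .
\end{equation}
Here $\mathsf E$ is a deterministic bounded $s\times s$ matrix, and $\mathsf Y$ belongs to a deterministic net in $\mathcal Q^s$ of polynomial size.

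\emph{The probability of \eqref{eq:approx} for fixed $\mathsf X,\mathsf Y$.} Let $\xi_j\in\R^s$ be the rows of $\mathsf X/(\varkappa\sqrt N)$. Then $|\xi_j|\le C/\Lambda$, and
\[
\mathfrak D(\mathsf X):=\det\Big(\Id+\sum_j\xi_j\xi_j^\top\Big)\le N^s .
\]
Split the indices into at most $\Lambda$ blocks of size at most $2N/\Lambda$. Each term of the Cauchy--Binet expansion of $\mathfrak D$ is nonnegative and involves at most $s$ rows. So some union $\mathcal J$ of $s$ blocks satisfies $\det(\Id+\sum_{j\in\mathcal J}\xi_j\xi_j^\top)\ge\Lambda^{-s}\mathfrak D$.

Condition on all entries except the $w_{ij}$ with $i\notin\mathcal J$ and $j\in\mathcal J$. The rows $i\notin\mathcal J$ of the matrix in \eqref{eq:approx}, divided by $\varkappa$, are then independent and have the form $R_i=\sum_{j\in\mathcal J}\sqrt Nw_{ij}\xi_j+\mathrm{const}$. We have $|\E\ee^{\ii u\sqrt Nw_{ij}}|\le\ee^{-cu^2}$ for $|u|\le c$. With $\mathbf g$ a standard Gaussian vector in $\R^s$, it follows that
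\[
\E\ee^{-|R_i|^2/2}=\E\ee^{\ii\mathbf g\cdot R_i}\le\E\exp\Big(-c\sum_{j\in\mathcal J}(\mathbf g\cdot\xi_j)^2\Big)+\Pb(|\mathbf g|>c\Lambda)\le C\Lambda^{s/2}\mathfrak D^{-1/2}.
\]
We multiply over $i$, use Markov's inequality, and note that $\mathfrak D^{|\mathcal J|}\le2^N$. The probability of \eqref{eq:approx} is thus at most $(C\Lambda^{s/2})^N\mathfrak D^{-N/2}$.

\emph{The sum over $\mathsf X$.} Let $d_l$ be the distance from the $l$-th column of $\mathsf X/(\varkappa\sqrt N)$ to the span of the previous columns. Then $\mathfrak D\ge\prod_l(1+d_l^2)$. Given the previous columns and $u\ge1$, a volume bound leaves at most $N^C(Cu)^N$ choices of the $l$-th column with $d_l\le u$. Summing dyadically, each column $l\ge2$ contributes a factor $\sum(1+d_l^2)^{-N/2}\le C^N$.

The first column has $d_1\ge T/(2\varkappa\Lambda)$, and we count its possible values. With $w'$ an independent copy of $w_{bd}$,
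\[
\|u\|_d^2=\tfrac12\E\big|\ee^{\ii u\sqrt N(w_{bd}-w')}-1\big|^2 .
\]
So $\|\cdot\|_d$ is even and subadditive, and $\|u\|_d\ge c|u|$ for $|u|\le c$. Two points of $\{\|u\|_d\le\varkappa\}$ at distance at most $c$ are therefore at distance $O(\varkappa)$. Consequently, all but $N/\Lambda$ coordinates of the first column have at most $C(1+T)$ possible values. The exceptional coordinates cost a factor $2^N(CT/\varkappa)^{N/\Lambda}\le4^N$. The total probability is at most
\[
\big(C\Lambda^{s/2}(1+T)\varkappa\Lambda/T\big)^N\le(C/\Lambda)^N.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:fourier}
Let $0\le\chi\le\omega$ be $N^{C\eps}$-regular. There is $C_*=C_*(p,R)$ such that, for every $D$,
\[
\big|\E\big[\chi(W)\ee^{\ii\zeta\cdot\sD(W)}\big]\big|=O(N^{-D})\qquad\text{uniformly for }N^{C_*\eps}\le\Gamma(\zeta)\le N^{1-C_*\eps}.
\]
\end{proposition}

\begin{proof}
Let $L=N^{1-C_*\eps/2}/\Gamma$, where $C_*$ is large compared with all the constants $C$ in the exponents below. Form a random set $\mathcal S$ by including each off-diagonal entry $\{b,d\}$ independently with probability $L(\pi_b+\pi_d)/N$. W.o.p., $|\mathcal S|\le2L$. Let $W'$ be a copy of $W$ independent of $\mathcal S$, and realize $W$ by resampling the entries of $W'$ in $\mathcal S$. Let $\E_e$ denote integration over $w_e$.

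\emph{Step 1: stability under resampling.} Let $F$ be $N^{C\eps}$-regular. Given $\mathcal S$, Burkholder's inequality yields, for $q\ge2$,
\[
\Big\|F(W)-\prod_{e\in\mathcal S}\E_eF(W)\Big\|_{q}^2\le C_q\sum_{e\in\mathcal S}\|(1-\E_e)F(W)\|_q^2\le C_qN^{C\eps}|\mathcal S|/N .
\]
The same holds for $W'$, with the same conditional mean. Hence $|F(W)-F(W')|\le N^{C\eps}\sqrt{L/N}$ w.o.p.

Taking $F=\tilde\omega$ shows that w.o.p.\ $\chi(W)=0$ unless $\tilde\omega(W')\ge\frac12$. We may thus restrict to the latter event. Next put $a_e=(\tilde\omega\,\partial_e\Phi)(W')$. By Lemma \ref{lem:grad}(a), we may take $F=\tilde\omega\,\partial_e\Phi/(N^{C\eps}\Gamma)$. So w.o.p., for every neighbor $H$ of $W$ in the support of $\chi$,
\begin{equation}\label{eq:lin}
|\partial_e\Phi(H)-a_e|\le N^{C\eps}\Gamma\sqrt{L/N}\le\sqrt\Gamma .
\end{equation}

\emph{Step 2: the linearized phase.} Apply Lemma \ref{lem:grad} at $W'$. By (b) and (c), the rows $b$ with $|\mathsf M\be_b|\ge N^{1/2-C\eps}\Gamma$ have total $\pi$-weight at least $N^{-C\eps}$. For these rows we apply Lemma \ref{lem:net} to $W'$, with
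\[
\bx_l=2\tilde\omega(W')N^{-1/2}\mathsf M_l\be_b,\qquad T=N^{-1/2+C\eps}\Gamma,\qquad\Lambda=N^{C'\eps}.
\]
Since $\bx(d)=N^{-1/2}a_{bd}$ for $d\neq b$, we obtain
\[
\sum_{d\ne b}\big(1-|\E_{bd}\,\ee^{\ii a_{bd}w_{bd}}|^2\big)\ge N^{1-C\eps}\min(1,\Gamma^2/N).
\]
Given $W'$, the sum $\sum_{e\in\mathcal S}(1-|\E_e\ee^{\ii a_ew_e}|^2)$ therefore has mean at least
\[
LN^{-C\eps}\min(1,\Gamma^2/N)=N^{-(C+C_*/2)\eps}\min(N/\Gamma,\Gamma)\ge2N^\eps .
\]
By Chernoff's bound, w.o.p.\ on $\{\tilde\omega(W')\ge\frac12\}$,
\begin{equation}\label{eq:cramer}
\sum_{e\in\mathcal S}\big(1-|\E_e\ee^{\ii a_ew_e}|^2\big)\ge N^\eps .
\end{equation}

\emph{Step 3: the nonlinear part.} Given $(W',\mathcal S)$, write
\[
\chi(W)\ee^{\ii\Phi(W)}=f\exp\Big(\ii\sum_{e\in\mathcal S}a_ew_e\Big).
\]
Consider the Hoeffding decomposition $f=\sum_{\mathcal T\subset\mathcal S}f_{\mathcal T}$, where $f_{\mathcal T}=\prod_{e\in\mathcal T}(1-\E_e)\prod_{e\in\mathcal S\setminus\mathcal T}\E_e\,f$. Fix a large $r$. If $|\mathcal T|<r$, then $f_{\mathcal T}$ is bounded by $2^r$ and depends on fewer than $r$ entries. By \eqref{eq:cramer}, all such terms together contribute at most $C_rN^{r}\ee^{-N^\eps/2}$.

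For the other terms, orthogonality gives
\begin{equation}\label{eq:ES}
\E\Big|\sum_{|\mathcal T|\ge r}f_{\mathcal T}\Big|^2\le\E\sum_{|\mathcal T|=r}\Big|\prod_{e\in\mathcal T}(1-\E_e)f\Big|^2 .
\end{equation}
The phase of $f$ has first derivatives at most $\sqrt\Gamma$ by \eqref{eq:lin}. By Lemma \ref{lem:grad}(a), its derivatives of order $j\ge2$ are $O((N^{C\eps}\sqrt\Gamma)^j)$. Hence $\prod_{e\in\mathcal T}\partial_e\,f=O((N^{C\eps}\sqrt\Gamma)^r)$ at all neighbors of $W$, w.o.p. Since $\prod_{e\in\mathcal T}(1-\E_e)f$ is an average of mixed differences of $f$, \eqref{eq:ES} is at most
\[
C_r(LN^{C\eps}\Gamma/N)^r\le C_rN^{-r\eps}.
\]
As $r$ is arbitrary, the proposition follows.
\end{proof}

\subsection{Construction of the regular observable}

We use the following special case of a theorem of Wongkew \cite{Won}. In bounded dimension, the $r$-neighborhood of the zero set of a nonzero polynomial of bounded degree occupies a fraction $O(r/r')$ of any ball of radius $r'\ge r$.

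\begin{proof}[Proof of Proposition \ref{prop:smooth}]
Enumerate the charts and set $\chi_i=\omega_i\prod_{j<i}(1-\omega_j)$. These functions are $N^{C\eps}$-regular and $\sum_i\chi_i\le1$. By Lemma \ref{lem:cover}, $\E\sum_i\chi_i(W)=1-O(N^{-2})$. As there are at most $N^{C\eps}$ charts, it suffices to approximate $\E[\chi(W)h(Z)]$ for one of them.

By John's theorem, there is a linear map $\mathsf L$ with $\Gamma(\mathsf L^\top\zeta)\asymp|\zeta|$. Let $\mu$ be the law of $\mathsf L\sD(W)$ weighted by $\chi(W)$. It is supported in the ball of radius $N^2$. Fix a Schwartz function $\mathsf k$ whose Fourier transform is $1$ on the unit ball and vanishes outside the ball of radius $2$. Let $\mathsf k_r$ be its dilation to scale $r$, with the same integral. Put
\[
r_0=N^{-(C_*+1)\eps},\qquad r_1=N^{-1+(C_*+1)\eps},\qquad r=N^\eps r_1 .
\]
By Proposition \ref{prop:fourier} and Fourier inversion, every integrable $g$ satisfies
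\begin{equation}\label{eq:band}
\Big|\int g*(\mathsf k_{r_1}-\mathsf k_{r_0})\,\dd\mu\Big|\le C_DN^{-D}\|g\|_{L^1}.
\end{equation}

We now recover $Z$ from the coordinates. The generalized eigenvalue problem $S_l'x=\upsilon S_lx$, $x^\top S_lx=1$, has eigenvalues $(\lambda_j-\gamma^l)/\delta^l$, $j\in J_l$. If they are simple, the eigenvectors are $x_j=\pm\Theta_l^{-1}\be_j$, and $S_l''x_j=\pm\sqrt N\sQ^\top\bu_j$. Choosing signs so that first nonzero coordinates are positive, we obtain a map $Z^*$ with $Z^*(\mathsf L\sD)=Z$ up to the $p$ signs. By the Tarski--Seidenberg theorem, $Z^*$ is semialgebraic of bounded complexity.

Let $\mathcal D$ be the part of the ball of radius $N^2$ where the $S_l$ are positive definite, the generalized eigenvalues are simple, and $|Z^*|\le N^\eps$. Let $f$ be $\one_{\mathcal D}$ times the average of $h(Z^*)$ over the signs. Write $\osc_rf(x)=\sup_{|x'-x|\le r}|f(x')-f(x)|$. We claim that, for every ball $\mathcal B$ of radius $r_0$,
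\begin{equation}\label{eq:osc}
\frac1{|\mathcal B|}\int_{\mathcal B}\osc_{2r}f\le CN^\eps r/r_0 .
\end{equation}
For the indicator of a semialgebraic set of bounded complexity, this holds without the factor $N^\eps$ by Wongkew's theorem. Indeed, the boundary of such a set lies in a hypersurface of bounded degree. This covers the case where $h$ is an indicator. If $h$ is Lipschitz, we use instead
\[
\osc_{2r}f\le C\osc_{2r}\one_{\mathcal D}+C\sum_{i=1}^{pR}\int_{-N^\eps}^{N^\eps}\osc_{2r}\one_{\mathcal D\cap\{Z_i^*>u\}}\,\dd u .
\]

Let $\mathsf k^+\ge0$ be a Schwartz function that is at least $1$ on the unit ball and has compactly supported Fourier transform. Set $g=(\osc_{2r}f)*\mathsf k_r^+$. Then $\osc_rf\le Cg$ and $g=g*\mathsf k_{r_1}$. By \eqref{eq:band} and \eqref{eq:osc},
\begin{equation}\label{eq:oscmu}
\int\osc_rf\,\dd\mu\le C\|g*\mathsf k_{r_0}\|_\infty+O(N^{-D})\le N^{-1+C\eps}.
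\end{equation}
The same argument applies to the indicator of the set where a generalized eigenvalue is multiple, restricted to the ball. This set lies in a hypersurface of bounded degree, so its indicator is bounded by its own oscillation. Its $\mu$-measure is thus at most $N^{-1+C\eps}$. Together with delocalization, this gives
\[
\E[\chi(W)h(Z)]=\int f\,\dd\mu+O(N^{-1+C\eps}).
\]
Moreover, $|f-f*\mathsf k_{r_1}|\le C\osc_rf+O(N^{-D})$. By \eqref{eq:oscmu} and \eqref{eq:band}, we conclude that
\[
\E[\chi(W)h(Z)]=\E\big[\chi(W)\,(f*\mathsf k_{r_0})(\mathsf L\sD(W))\big]+O(N^{-1+C\eps}).
\]
The derivatives of order $j$ of $f*\mathsf k_{r_0}$ are $O(r_0^{-j})$. By Lemma \ref{lem:grad}(a), the derivatives of order $j\ge1$ of $\mathsf L\sD$ are $O(N^{Cj\eps})$ on $\Af\cap\operatorname{supp}\chi$. The function inside the last expectation is therefore $N^{C\eps}$-regular, and it does not depend on the law of $W$. We let $F$ be its sum over the charts.
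\end{proof}

\section{Proof of main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Orthants are semialgebraic. Admissibility is preserved by bounded linear maps, up to a change of $M$. It is therefore enough to treat $\E h(Z(W))$ for admissible $h$. Let $F$ be given by Proposition \ref{prop:smooth}. We apply Lemma \ref{lem:extra} to $F$ with $r\ge1/\eps$, conditionally on the auxiliary matrices, so that $t=N^{-C\eps}$. Using Proposition \ref{prop:smooth} for $W$ and for each $W_{it}$, we get
\[
\E h(Z(W))=\sum_{i=1}^r(-1)^{i+1}\binom ri\E h(Z(W_{it}))+O(N^{-1+C\eps}).
\]
Each $W_{it}$ has the form required in Theorem \ref{thm:dyn}, and $K(W_{it})=K(W)$. So every expectation on the right equals $\int h\,\dd\mathcal N(0,\Sigma(W))+O(N^{-1+C\eps})$. The coefficients sum to $1$. Since $C$ depends only on $p$ and $R$, we conclude by taking $\eps$ small.
\end{proof}

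\begin{proof}[Proof of Corollary \ref{cor:entries}]
We have $\dd_{\rm TV}(G_N,\widehat G_N)\le C\|\sQ^\top K\sQ\|$. The entries of $K$ are $O(N^{-3/2})$, so its restriction to $O(\sqrt N)$ coordinates has norm $O(N^{-1})$. This proves (i). Part (ii) follows from
\[
\dd_{\rm K}\big(\mathcal N(0,1+u),\mathcal N(0,1)\big)=\frac{|u|}{2\sqrt{2\pi\ee}}+O(u^2),
\]
applied with $u=U_3(\gamma_k)\scp{\bq}{K\bq}=O(N^{-1/2})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tv}]
We use the reverse heat flow of \cite[Lemma 4.1]{Bou}, in the form of \cite[Lemma 3.6 and Remark 3.7]{BL26}. It states that for smooth $W$, $\theta\in(0,1)$ and $D>0$, there are a generalized Wigner matrix $H_0$ and $t\asymp N^{-\theta}$ with $\dd_{\rm TV}(W,H_t)\le CN^{-D}$. By Cauchy--Schwarz, the entries of $K(W)-K(H_t)$ are $O(N^{-D/2})$. The result follows from Theorem \ref{thm:dyn}, with $\theta$ small and $D$ large.
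\end{proof}

\appendix

\section{The expected spectral measure}\label{app:mean}

\begin{proof}[Proof of Lemma \ref{lem:global}]
Write $G_{\bx\by}=\scp{\bx}{G\by}$ and $G_{a\by}=\scp{\be_a}{G\by}$. By \eqref{eq:local}, w.o.p.\ $|G_{\bx\by}-m\scp\bx\by|\le N^{-1/2+\xi}\eta^{-C}$ for $|E|\le 4$ and $0<\eta\le1$; for $\eta\le N^{-1/2}$ this bound is trivial. The Helffer--Sj\"ostrand formula, with an almost analytic extension of high order, gives the first claim. The Stieltjes transform of $U_3\,\dd\rho$ is $-m^4$. So the second claim follows in the same way from
\begin{equation}\label{eq:EG}
\E G_{\bx\by}=m\scp\bx\by-m^4\scp{\bx}{K\by}+O(N^{-1+\xi}\eta^{-C}).
\end{equation}
To prove this we may assume $\eta\ge N^{-1/2}$. We call errors of the size in \eqref{eq:EG} negligible.

Let $s_{ab}=\E w_{ab}^2$. The identity $WG=\Id+zG$ and the cumulant expansion give
\[
\scp\bx\by+z\E G_{\bx\by}=\sum_{a,b}x_a\,\E\Big[s_{ab}\,\partial_{ab}G_{b\by}+\tfrac12K_{ab}\,\partial_{ab}^2G_{b\by}\Big]+\mathcal R .
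\]
Note that
\begin{equation}\label{eq:l1}
\sum_{a,b}|x_a|(|G_{a\by}|+|G_{b\by}|)\le2N/\eta .
\end{equation}
By the resolvent identity, $|\partial_{ab}^3G_{b\by}|\le C(1+|w_{ab}|)\eta^{-4}(|G_{a\by}|+|G_{b\by}|)$ when the left side is evaluated with $w_{ab}$ replaced by any number of smaller modulus. The remainder $\mathcal R$ carries fourth moments, which are $O(N^{-2})$, so it is negligible by \eqref{eq:l1}. The terms with $a=b$ are negligible too, so we may use the off-diagonal formulas for all derivatives.

The second order term is $-\sum_{a,b}x_as_{ab}(G_{bb}G_{a\by}+G_{ab}G_{b\by})$. By \eqref{eq:avg} and $\sum_a|x_a||G_{a\by}|\le\eta^{-1}$, its first part is $-mG_{\bx\by}$ up to a negligible error. For the second part, apply \eqref{eq:local} to the deterministic vector $(Ns_{ab}x_a)_a$, whose norm is bounded. This gives
\[
\Big|\sum_ax_as_{ab}G_{ab}\Big|\le CN^{-1}(|x_b|+N^\xi\Psi).
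\]
By Cauchy--Schwarz in $b$, the second part is negligible.

The third order term is
\[
\sum_{a,b}x_aK_{ab}\big(G_{aa}G_{bb}G_{b\by}+2G_{ab}G_{bb}G_{a\by}+G_{ab}^2G_{b\by}\big).
\]
By \eqref{eq:local}, \eqref{eq:l1} and $|K_{ab}|\le CN^{-3/2}$, it equals $m^2\scp{K\bx}{G\by}$ up to a negligible error. Since $|K\bx|\le CN^{-1/2}$, \eqref{eq:local} allows us to replace this by $m^3\scp{\bx}{K\by}$. Using $z+m=-1/m$, we obtain \eqref{eq:EG}.
\end{proof}

\section{Optimality of the exponent}\label{app:lower}

\begin{proposition}
For $W=\Xi$ and a single projection $X_N$, we have $\inf_{u>0}\dd_{\rm K}(X_N,\mathcal N(0,u^2))\ge c/N$ for large $N$.
\end{proposition}

\begin{proof}
The density of $X_N$ is proportional to $(1-x^2/N)_+^{(N-3)/2}$. Let $\phi$ be the standard normal density. For bounded $x\ge0$, expanding gives
\[
\Pb(0\le X_N\le x)=\int_0^x\phi+\frac{x^3-3x}{4N}\phi(x)+O(N^{-2}).
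\]
Suppose that the distance to $\mathcal N(0,u_N^2)$ were $o(1/N)$ along a subsequence. Taking $x=\sqrt3$ gives $u_N=1+o(1/N)$. Taking $x=1$ then gives a contradiction.
\end{proof}

\end{document}
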